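\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\sM}{\mathsf M}

\title[Shock waves in the relativistic Fermi gas]{Shock waves of arbitrary strength\\ in the relativistic Fermi gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study plane shock waves in a relativistic gas of fermions, both for the Euler system and for the Uehling--Uhlenbeck equation with constant cross section. By estimating ratios of Fermi--Dirac integrals, we prove that the Euler system is genuinely nonlinear at every temperature and chemical potential, and we determine all its standing shocks. We then prove that every admissible shock, whatever its strength and however degenerate the gas, has a continuous kinetic profile. The cubic part of the quantum collision operator has no smoothing effect. Compactness comes instead from its sign, which is dissipative on oscillations when the particles are fermions.
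\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A basic question in gas dynamics is the \emph{shock structure problem}. The Euler system describes a shock as a jump between two equilibrium states. One asks whether a finer description of the gas has a continuous travelling wave that joins them.

The answer depends on the description. In dissipative hyperbolic theories there is no continuous structure above a critical shock speed \cite{Ruggeri}; see \cite{OD} for the Israel--Stewart theory. Certain second-order models of barotropic relativistic fluids have profiles of every strength \cite{Freistuhler}. For the classical Boltzmann equation, profiles of weak shocks were constructed in \cite{NT,CN,LY,MZ}, and recently for mixtures \cite{DLZ} and for the Landau equation \cite{ABN}. In \cite{ABN}, large shocks are described as a long-term goal of the theory. Large profiles are known for simplified models with a single conservation law \cite{Golse}, including one for fermions in a scattering background \cite{BCS}. Steady problems with boundaries are treated in \cite{AN} and, for the relativistic Boltzmann equation, in \cite{JY,WLJ}.

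The purpose of this paper is to solve the shock structure problem for a quantum gas. We consider relativistic fermions, such as the electrons of a dense star. We know of no earlier construction of a shock profile for the Uehling--Uhlenbeck equation, even for weak shocks or in the non-relativistic case.

We take the particle mass, the speed of light and the Boltzmann constant equal to one. A particle of momentum $p\in\R^3$ has energy $p^0=\sqrt{1+|p|^2}$ and velocity $\hat p=p/p^0$, and we write $v=p^1/p^0$. The Minkowski product $p\cdot q$ has signature $(+,-,-,-)$. In the rest frame of a plane shock, the occupation number $0\le f(x,p)\le1$ satisfies \cite{UU,CK,EMV}
\begin{equation}\label{UU}
v\,\partial_xf=Q(f):=\int_{\R^3}v_\phi\av{f'f'_*(1-f)(1-f_*)-ff_*(1-f')(1-f'_*)}dq .
\end{equation}
Here $f,f_*,f',f'_*$ are the values at $p,q,p',q'$, where $p+q=p'+q'$ as four-vectors. The bracket is the uniform average over the direction of $p'$ in the center-of-momentum frame, and
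\[
v_\phi=\frac{g\sqrt s}{2p^0q^0},\qquad g=g(p,q)=\sqrt{2(p\cdot q-1)},\qquad s=g^2+4 .
\]
The constant cross section has been removed by scaling $x$. We set
\[
\|f\|_N=\int|f|\,(p^0)^Ndp,\qquad \rho=\|f\|_0 .
\]
A function of $p$ is \emph{admissible} if $0\le f\le1$, it is invariant under rotations about the $p^1$ axis, and all $\|f\|_N$ are finite. A family is \emph{uniformly admissible} if, in addition, each $\|f\|_N$ is bounded on it. A \emph{solution} is a uniformly admissible family $f(x,\cdot)$ which, for almost every $p$, is absolutely continuous in $x$ and satisfies the equation.

The equilibria of interest are the Fermi--Dirac states
\begin{equation}\label{FD}
J(p)=\Big[1+\exp\frac{\sqrt{1+u^2}\,p^0-up^1-\mu}{T}\Big]^{-1},\qquad T>0,\quad \mu,u\in\R .
\end{equation}
Such a state moves with velocity $V=u/\sqrt{1+u^2}$. We denote by $n,e,P$ its proper number density, energy density and pressure, by $S$ its entropy per particle, by $h=(e+P)/n$ its enthalpy and by $c_s$ its sound speed. The fluxes
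\[
\Phi(f)=(j,W,\Pi)=\int v\,(1,p^0,p^1)f\,dp
\]
are constant along solutions, and
\begin{equation}\label{fluxJ}
\Phi(J)=\big(nu,\ nhu\sqrt{1+u^2},\ nhu^2+P\big).
\end{equation}
Thus $\Phi(J_-)=\Phi(J_+)$ are the Rankine--Hugoniot conditions.

The general theory of relativistic shocks assumes convexity properties of the equation of state \cite{Taub,Israel}. For the non-degenerate gas with Synge energy, Ruggeri, Xiao and Zhao \cite{RXZ} verified them at all temperatures. Their idea is to write each structural condition as an inequality for ratios of the equilibrium integrals, which are Bessel functions, to prove it on the whole range, and to deduce the global structure of the shock curves. We apply this idea to the Fermi gas. The integrals now depend on two parameters, and we estimate their ratios by log-concavity.

\begin{theorem}\label{fluid}
For every $T>0$ and $\mu\in\R$ one has $0<c_s^2<1/3$, and the acoustic fields of the relativistic Euler system are genuinely nonlinear. At most two Fermi--Dirac states have the same fluxes with $j>0$. If there are two, one is supersonic $(V>c_s)$, and the other is subsonic and has larger entropy. Every state with $V>c_s$ belongs to such a pair.
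\end{theorem}

This global information identifies the end states in our main result.

\begin{theorem}\label{main}
Let $J_-\neq J_+$ be Fermi--Dirac states, with $u_->0$. Equation \eqref{UU} has a solution on $\R$ such that $f(x,\cdot)\to J_\pm$ in $L^1$ as $x\to\pm\infty$ if and only if
\[
\Phi(J_-)=\Phi(J_+)\qquad\text{and}\qquad J_-\ \text{is supersonic}.
\]
The solution is continuous on $\R\times\R^3$ and satisfies $0<f<1$. It converges to $J_\pm$ locally uniformly in $p$ and in every norm $\|\cdot\|_N$.
\end{theorem}

There is no restriction on the Mach number, the Lorentz factor or the degeneracy. Moving and oblique shocks are obtained by a Lorentz transformation.

Quantum statistics creates two difficulties at the kinetic level. First, the exclusion principle suppresses collisions, so the collision frequency has no obvious lower bound. We show that the momentum flux $\Pi$ alone limits this suppression at high energy. Second, the cubic term $f'f'_*f_*$ is not compact: if $\psi$ is a collision invariant, it transfers an oscillation $e^{i\lambda\psi}$ from $p',q',q$ to $p$. We show that for fermions this resonance enters the $L^2$ balance as minus a square.

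Several tools come from elsewhere. The weak continuity of the collision operator goes back to Dolbeault \cite{Dolbeault} and Lions \cite{Lions}, and the classification of its non-relativistic equilibria to Lu \cite{Lu}. We use Carleman's representation, moment inequalities of Povzner type, and Strichartz's $L^4$ estimate \cite{Strichartz}. Recovering strong convergence from a sign is the mechanism of Browder's condition $(S)_+$ \cite{Browder}. Approximating a front on slabs, with a normalization at the center, is classical in combustion theory \cite{BNS}.

We begin with the entropy principle. The longer estimates are placed in three appendices.

\section{Entropy principle and main field}

We write the collision operator as
\[
Q(f)=(1-f)A[f]-fB[f]=A[f]-\nu[f]f,\qquad \nu=A+B,
\]
\[
A[f]=\int v_\phi(1-f_*)\av{f'f'_*}dq,\qquad B[f]=\int v_\phi f_*\av{(1-f')(1-f'_*)}dq .
\]
Note that $A[f]\le Q^+(f):=\int v_\phi\av{f'f'_*}dq$. The symmetries of the collision measure give
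\begin{equation}\label{weak}
\int\varphi\,Q(f)\,dp=\frac12\iint v_\phi ff_*\av{(1-f')(1-f'_*)(\varphi'+\varphi'_*-\varphi-\varphi_*)}dq\,dp .
\end{equation}
By Lemma \ref{cont} in Appendix 1, a solution satisfies $|v\partial_xf|\le\nu\le C$ on bounded sets of $p$. Since $0\le f\le1$, it is uniformly continuous in $x$ with values in $L^1$. The modulus of continuity depends only on the moment bounds.

\subsection{Relative entropy flux}
Let $\cL(f)=\log\frac{f}{1-f}$ and $\psi=(1,p^0,p^1)$. For the state \eqref{FD} we have $\cL(J)=\mathbf u'\cdot\psi$, where
\[
\mathbf u'=T^{-1}\big(\mu,-\sqrt{1+u^2},u\big)
\]
is the main field of \cite{RS}. The entropy flux is
\[
H(f)=\int v\,\{f\log f+(1-f)\log(1-f)\}\,dp,\qquad H(J)=-jS .
\]
Fix a reference state $J$ and put $\eta(f|J)=f\log\frac fJ+(1-f)\log\frac{1-f}{1-J}\ge0$. The relative entropy flux is
\begin{equation}\label{E}
\cE(f)=\int v\,\eta(f|J)\,dp=H(f)-H(J)-\mathbf u'\cdot\big(\Phi(f)-\Phi(J)\big).
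\end{equation}
The integrand of $H$ is bounded by $2p^0f+e^{-p^0}$. Hence $H$ and $\cE$ are bounded and $L^1$-continuous on uniformly admissible families.

\subsection{Entropy production}
With $X=f'f'_*(1-f)(1-f_*)$ and $Y=ff_*(1-f')(1-f'_*)$, let
\[
D(f)=\frac14\iint v_\phi\av{(X-Y)\log\frac XY}dq\,dp\in[0,\infty].
\]
Since $(X-Y)\log(X/Y)\ge4(\sqrt X-\sqrt Y)^2$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{QD}
\|Q(f)\|_0\le C\rho\sqrt{D(f)} .
\end{equation}

\begin{proposition}\label{Hthm}
Let $0\le t\le1$ and let $f$ be a solution of $v\partial_xf=tQ(f)+(1-t)(J-f)$. Then for $x_1<x_2$,
\[
\cE(f(x_2))+\int_{x_1}^{x_2}\Big\{tD(f)+(1-t)\int(f-J)\big(\cL(f)-\cL(J)\big)dp\Big\}dx\le\cE(f(x_1)).
\]
In particular, an admissible function with $Q(f)=0$ has $D(f)=0$.
\end{proposition}

\begin{proof}
The function $f_\epsilon=(1-\epsilon)f+\epsilon J$ satisfies $|\cL(f_\epsilon)|\le|\log\epsilon|+Cp^0$. It solves the same equation up to an error which is $O(\epsilon)$ in $\|\cdot\|_1$. We multiply by $\cL(f_\epsilon)-\cL(J)$ and use \eqref{weak}. This gives the statement for $f_\epsilon$ up to an error $O(\epsilon|\log\epsilon|)$. Fatou's lemma concludes the proof.
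\end{proof}

\section{Relativistic Euler system for the Fermi gas}

In this section we prove Theorem \ref{fluid}. In the rest frame put, for $E>1$,
\[
F(E)=\frac1{1+e^{(E-\mu)/T}},\qquad w=-F',\qquad \cN(E)=\frac{4\pi}3(E^2-1)^{3/2}.
\]
Then $n=\int\cN'F\,dE$, $e=\int E\cN'F\,dE$ and $P=\int\cN F\,dE$, and the Gibbs equation is $T\,dS=dh-dP/n$.

\subsection{Characteristic velocities}
Introduce
\[
dm=\cN'w\,dE,\qquad \chi(E)=\frac{\cN}{\cN'}=\frac13\Big(E-\frac1E\Big).
\]
Integration by parts gives $n=\int\chi\,dm$ and $e+P=\int E\chi\,dm$. A variation of $(\mu,T)$ changes $F$ by $w\ell$, where $\ell=d\mu+(E-\mu)\,dT/T$ is an arbitrary affine function of $E$. Therefore
\begin{equation}\label{var}
dn=\int\ell\,dm,\qquad de=\int E\ell\,dm,\qquad dP=\int\chi\ell\,dm .
\end{equation}

Let $\partial=n\,\partial/\partial n$ at constant $S$, so that $\partial n=n$ and $\partial e=e+P$. By \eqref{var}, the corresponding $\ell$ is the orthogonal projection of $\chi$ onto the affine functions in $L^2(m)$. From now on $\ell$ denotes this projection. Its slope $b$ is the regression coefficient of $\chi$ on $E$. Since $1/3<\chi'<2/3$, we have
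\begin{equation}\label{b}
\tfrac13<b<\tfrac23,\qquad \partial T=bT,\qquad K:=\partial P=\int\ell^2dm .
\end{equation}
As $\chi<E/3$, it follows that
\[
0<c_s^2=\frac K{e+P}\le\frac{\int\chi^2dm}{\int E\chi\,dm}<\frac13 .
\]
The characteristic velocities $V$ and $(V\pm c_s)/(1\pm Vc_s)$ are thus distinct and sub-luminal.

At constant $n$, \eqref{var} shows that $e$ increases with $T$ and that $dP=b\,de$. Hence
\begin{equation}\label{dP}
dP=c_s^2h\,dn+bnT\,dS,
\end{equation}
and $h$ and $S$ increase with $T$ at constant $n$. Both tend to infinity as $T\to\infty$. As $T\to0$, $F$ tends to a step function, so
\[
S\to0,\qquad h\to h_0(n)=\sqrt{1+(3n/4\pi)^{2/3}},
\]
locally uniformly in $n$. In particular, $(n,S)\in(0,\infty)^2$ are global coordinates.

\begin{lemma}\label{pos}
If the reference state $J$ has $V>c_s$, then $\cE(\tilde J)>0$ for every Fermi--Dirac state $\tilde J\ne J$ whose main field is close enough to that of $J$.
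\end{lemma}

\begin{proof}
In the main field, the Euler system reads $\mathbf A_0\partial_t\mathbf u'+\mathbf A_1\partial_x\mathbf u'=0$, with
\[
\mathbf A_0=\int\psi\otimes\psi\,J(1-J)\,dp>0,\qquad \mathbf A_1=\int v\,\psi\otimes\psi\,J(1-J)\,dp .
\]
The eigenvalues of $\mathbf A_0^{-1}\mathbf A_1$ are the characteristic velocities, and these are positive. So $\mathbf A_1>0$. As a function of the main field, $\cE$ vanishes at $J$ together with its gradient, and its Hessian there is $\mathbf A_1$.
\end{proof}

\subsection{Genuine nonlinearity}
The criterion of \cite{RXZ} is $(e+P)e_{PP}-2e_P(e_P-1)<0$, with derivatives taken at constant $S$. Its left side equals $-2c_s^{-4}\mathcal G$, where
\begin{equation}\label{G}
\mathcal G=\partial\log c_s+1-c_s^2=\frac12\Big(\frac{\partial K}K+1-3c_s^2\Big).
\end{equation}

\begin{proposition}\label{gnl}
For all $T>0$ and $\mu\in\R$, one has $\partial K>\frac23K$. Hence $\mathcal G>\frac13$.
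\end{proposition}

The proof is given in Appendix 3.

\subsection{Structure of the shock curves}
Fix the values $j>0$ and $W$ of some Fermi--Dirac state. By \eqref{fluxJ}, the states with these two fluxes are given by
\[
n=j/u,\qquad h\sqrt{1+u^2}=W/j .
\]
For a given $u>0$ there is one such state if $h_0(j/u)^2(1+u^2)<W^2/j^2$, and none otherwise. The left side is convex in $\log u$ and tends to infinity at both ends. So the states form a smooth curve over an interval $0<u_1<u<u_2<\infty$, and $S\to0$ at its endpoints.

Along this curve $dh=-hV^2du/u$, $dh=-u\,d(hu)$ and $\Pi=jhu+P$. The Gibbs equation and \eqref{dP} then give
\begin{equation}\label{curve}
(1+b)\,T\frac{dS}{du}=\frac hu\,(c_s^2-V^2),\qquad d\Pi=-nT\,dS .
\end{equation}
At a sonic point we have $dS/du=0$, and therefore
\[
u\frac{d}{du}(V-c_s)=V(1-V^2)+\partial c_s=c_s\mathcal G>0 .
\]
Thus there is at most one sonic point. There is exactly one, namely the point where $S$ attains its maximum $S_*$. It separates a subsonic branch, with smaller $u$, from a supersonic branch. Each branch is parametrized by $S\in(0,S_*]$.

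By \eqref{curve}, the functions $\Pi_{\rm sub}(S)$ and $\Pi_{\rm sup}(S)$ are strictly decreasing, and they agree at $S_*$. At equal entropy the subsonic state has the larger $n$, and by \eqref{b} also the larger $T$. Hence
\[
\Pi_{\rm sub}(S)-\Pi_{\rm sup}(S)=\int_S^{S_*}\big[(nT)_{\rm sub}-(nT)_{\rm sup}\big]\,dS>0\qquad(0<S<S_*).
\]
So each value of $\Pi$ is taken at most once on each branch. For every $S_-<S_*$ there is exactly one $S_+$ with $\Pi_{\rm sub}(S_+)=\Pi_{\rm sup}(S_-)$, and it lies in $(S_-,S_*)$. This proves Theorem \ref{fluid}.

\section{The Uehling--Uhlenbeck equation in a slab}

From now on the reference state $J=J_-$ is supersonic, with fluxes $\Phi_-=(j_-,W_-,\Pi_-)$. We denote by $J_+$ its subsonic partner. By \eqref{E} and Theorem \ref{fluid},
\begin{equation}\label{jump}
\cE(J_+)=-j_-(S_+-S_-)<0 .
\end{equation}
The symbol $\rightharpoonup$ denotes weak-$*$ convergence in $L^\infty$, unless stated otherwise.

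\subsection{Oscillations and the sign of the cubic term}

\begin{proposition}\label{osc}
Let $f_i\rightharpoonup f$ be a uniformly admissible sequence. Then
\begin{enumerate}
\item[(i)] $A[f_i]\to A[f]$ weakly in $L^1$;
\item[(ii)] $\nu[f_i]\to\nu[f]$ strongly in $L^1_{\rm loc}$;
\item[(iii)] $\limsup\int(f_i-f)A[f_i]\,dp\le0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\sigma=dp/p^0$, regarded as a measure on the mass shell in $\R^4$. By \eqref{delta},
\begin{align*}
\cI(a_1,a_2,a_3,a_4)&:=\iint v_\phi\,a_1(p)a_2(q)\av{a_3(p')a_4(q')}dq\,dp\\
&=\frac1{4\pi}\int_{\R^4}s\,(a_1\sigma*a_2\sigma)\,(a_3\sigma*a_4\sigma).
\end{align*}
Suppose first that the four arguments are bounded sequences, supported in a fixed ball, which converge weakly-$*$. We claim that $\cI$ passes to the limit if one of them is independent of $i$.

Since $\sigma*\sigma\le2\pi$, we have $|a\sigma*a\sigma|^2\le2\pi\,(a^2\sigma*a^2\sigma)$. Hence $\|\widehat{a\sigma}\|_{L^4}\le C\|a\|_{L^2}$. The weight $s=2+2p\cdot q$ is a finite sum of products, so it can be absorbed into $a_1$ and $a_2$. By Plancherel's theorem, $\cI$ is then a finite sum of integrals of products of four such Fourier transforms. Each transform converges pointwise and is bounded in $L^4$. The product of three of them converges weakly in $L^{4/3}$, and the fourth is fixed. This proves the claim.

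The support condition can be dropped if the first two arguments, or the last two, are bounded in $\|\cdot\|_1$. Indeed, collisions with total energy above $R$ then contribute $O(1/R)$.

Statement (i) is the claim for $\cI(a,1-f_i,f_i,f_i)$ with a fixed $a\in L^\infty$. For (ii), the cubic terms cancel in
\[
\nu[f]=\int v_\phi\av{f_*+f'f'_*-f_*f'-f_*f'_*}dq .
\]
Every term of $\int a_i\nu[f_i]\,dp$ therefore has an argument equal to $1$. We take for $a_i$ the sign of $\nu[f_i]-\nu[f]$ on a ball, and pass to a weakly convergent subsequence.

For (iii), put $d_i=f_i-f\rightharpoonup0$ and expand $\cI(d_i,1-f-d_i,f+d_i,f+d_i)$. All terms with a fixed argument tend to zero. The only other term is
\[
-\cI(d_i,d_i,d_i,d_i)=-\frac1{4\pi}\int_{\R^4}s\,(d_i\sigma*d_i\sigma)^2\le0 .\qedhere
\]
\end{proof}

We shall use (ii) in integrals over all of $\R^3$ which contain a factor $f_i$. This is allowed because $A$ has bounded moments and $B$ is bounded.

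\subsection{States without entropy production}

\begin{lemma}\label{equil}
If $f$ is admissible and $Q(f)=0$, then either $f$ is a Fermi--Dirac state, or $f\in\{0,1\}$ almost everywhere. In the second case $H(f)=0$.
\end{lemma}

\begin{proof}
Suppose that $\{0<f<1\}$ has positive measure. The set $O=\{A[f]>0,\ B[f]>0\}$ is open by Lemma \ref{cont}. If $Z$ is a bounded subset of $\{0<f<1\}$ of positive measure, then $\cI(1_Z,1_Z,1_Z,1_Z)>0$, and so $Z$ meets $O$. Thus $O$ is not empty. On $O$ we have $f=A/\nu\in(0,1)$ almost everywhere.

Consider a collision with $p\ne q$ and $q,p',q'\in O$. The nearby collisions with the same $p$ contribute positively to both $A$ and $B$, so $p\in O$. This property of $O$ is Lorentz invariant. Choose a frame in which some $q\in O$ is at rest. If $O\neq\R^3$, take $p\notin O$ of least energy. There is a collision of $p$ and $q$ with $p'^0=q'^0=(p^0+1)/2<p^0$. Then $p',q'\in O$ and hence $p\in O$, a contradiction.

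Therefore $f$ is continuous and $0<f<1$. Since $D(f)=0$, the function $\cL(f)$ is a continuous collision invariant. Every $C^2$ collision invariant is an affine function of the four-momentum \cite{CK}. The same holds for continuous ones, by mollification over the Lorentz group. Integrability and axial symmetry now give the form \eqref{FD}.
\end{proof}

\begin{proposition}\label{static}
Let $f_i$ be uniformly admissible, with $D(f_i)\to0$. Then a subsequence converges in every norm $\|\cdot\|_N$ to some $f$ with $Q(f)=0$.
\end{proposition}

\begin{proof}
We may assume that $f_i\rightharpoonup f$. By \eqref{QD}, $Q(f_i)\to0$ in $L^1$, and Proposition \ref{osc} gives $Q(f)=0$. It also gives
\[
\int\nu[f](f_i-f)^2dp=\int(f_i-f)A[f_i]\,dp-\int(f_i-f)Q(f_i)\,dp+o(1)\le o(1).
\]
If $f$ is a Fermi--Dirac state, then $\nu[f]$ is continuous and positive, so $f_i\to f$ in $L^1_{\rm loc}$. If $f\in\{0,1\}$, the same conclusion follows from $0\le f_i\le1$. The moment bounds control the tails.
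\end{proof}

\subsection{A priori estimates}
For $\lambda\ge0$, let $J_\lambda$ be the state obtained from $J$ by increasing $\mu$ by $\lambda$. We consider \eqref{UU} on $[-L,L]$, $L\ge1$, with
\begin{equation}\label{bc}
f(-L,p)=J(p)\quad(v>0),\qquad f(L,p)=J_\lambda(p)\quad(v<0).
\end{equation}
Put $j_0=j_-/2$ and $\Pi_0=2\Pi_-$, and fix $\lambda_*$ such that $\int_{v<0}vp^1J_{\lambda_*}dp>\Pi_0$. We write $f^\sharp(p)=\sup_x|f(x,p)|$.

\begin{proposition}\label{apriori}
There are positive constants $\delta_0,C_*,C_N$, depending only on $J$ and $N$, with the following property. Let $0<\delta\le\delta_0$, and let $f$ solve \eqref{UU}, \eqref{bc} with $\cE(f(0))\ge-\delta$. Then
\begin{gather}
|\Phi(f)-\Phi_-|\le C_*\sqrt\delta,\qquad \rho>j_0,\qquad \Pi<\Pi_0,\qquad \lambda<\lambda_*,\label{ap1}\\
\int_{-L}^LD(f)\,dx\le C_*,\qquad \sup_x\|f(x)\|_N\le C_N,\qquad \|f^\sharp\|_1\le C_*L .\label{ap2}
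\end{gather}
\end{proposition}

\begin{proof}
By \eqref{bc} and Proposition \ref{Hthm},
\[
0\le\int_{v<0}|v|\,\eta(f(-L)|J)\,dp=-\cE(f(-L))\le\delta .
\]
Since $\eta(f|J)\ge f\log(f/J)-f+J$, Young's inequality gives
\[
\sqrt\delta\,p^0|f-J|\le\eta(f|J)+J\big(e^{\sqrt\delta p^0}-1-\sqrt\delta\,p^0\big).
\]
We multiply by $|v|$ and integrate over $v<0$ at $x=-L$. For small $\delta_0$ this gives the first bound in \eqref{ap1}. The next two follow, because $\rho\ge j$. The integrand of $\Pi$ is nonnegative, so evaluating $\Pi$ at $x=L$ gives $\lambda<\lambda_*$. Consequently
\[
\cE(f(L))\ge-\int_{v<0}|v|\,\eta(J_\lambda|J)\,dp\ge-C,
\]
and Proposition \ref{Hthm} bounds $\int D\,dx$.

Let $r$ be large and let $\varphi$ be the weight of Lemma \ref{povzner} in Appendix 2. The function $y(x)=\int v\varphi f\,dp$ satisfies $|y|\le C\|f\|_r$ and
\[
y'\le-c\rho\|f\|_r+C\le-c'|y|+C,\qquad y(-L)\le C,\qquad y(L)\ge-C .
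\]
Using this inequality forward from $-L$ bounds $y$ from above. Using it backward from $L$ bounds $y$ from below. Hence $\int_I\rho\|f\|_r\,dx\le C$ on every unit interval $I$.

Now $z_r(x)=\int|v|(p^0)^rf\,dp$ satisfies $z_r+|z_r'|\le C\rho\|f\|_r$, so $z_r$ is bounded uniformly in $x$ and $L$. Since $f\le1$,
\[
\|f\|_N\le\int_{|v|\le(p^0)^{-N-4}}(p^0)^Ndp+z_r\le C_N\qquad(r\ge2N+4).
\]
Finally, $f^\sharp\le J_{\lambda_*}+|v|^{-1}\int_{-L}^LA[f]\,dx$. We use this where $|v|>(p^0)^{-5}$, and $f^\sharp\le1$ elsewhere. This gives the last bound in \eqref{ap2}.
\end{proof}

\subsection{Existence of normalized solutions}

\begin{proposition}\label{slab}
For every $L\ge1$ and $0<\delta\le\delta_0$, there are $\lambda\in(0,\lambda_*)$ and a solution of \eqref{UU}, \eqref{bc} with $\cE(f(0))=-\delta$.
\end{proposition}

\begin{proof}
We use the Leray--Schauder alternative in the following form \cite{GD}. Let $U$ be a relatively open subset of a closed convex set $\mathcal K$ in a Banach space. Let $\mathcal T:[0,\tau_*]\times\overline U\to\mathcal K$ be continuous with precompact range, and let $\mathcal T(0,\cdot)$ be a constant in $U$. Then $\mathcal T(\tau,f)=f$ for some $(\tau,f)$ with $f\in\partial U$ or $\tau=\tau_*$.

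\emph{Step 1: a regularized map.} We work in $\mathcal X=L^1(p^0dp;C[-L,L])$, whose norm is $\|f^\sharp\|_1$. With $R=C_*L+1$, and with $N_0$ and $a_N$ to be chosen, let
\begin{align*}
\mathcal K&=\{f\in\mathcal X:\ 0\le f\le1,\ f\text{ axially symmetric},\ \|f^\sharp\|_N\le a_N\text{ for all integers }N\ge N_0\},\\
U&=\{f\in\mathcal K:\ \|f^\sharp\|_1<R,\ \min_x\rho>j_0,\ \max_x\Pi<\Pi_0,\ \cE(f(0))>-\delta\}.
\end{align*}
Let $\sM$ be convolution in $p$ with a smooth radial probability density supported in $|p|\le\epsilon\le1$. For $0\le\tau\le\tau_*:=1+\lambda_*$, put $t=\min(\tau,1)$ and $\lambda=(\tau-1)_+$. We define $\tilde f=\mathcal T(\tau,f)$ by \eqref{bc} and
\begin{equation}\label{map}
v\partial_x\tilde f+\tilde\nu\tilde f=\tilde A,\qquad \tilde A=t\,\sM A[\sM f]+(1-t)J,\qquad \tilde\nu=t\,\sM\nu[\sM f]+1-t .
\end{equation}
Since $0\le\tilde A\le\tilde\nu$, we have $0\le\tilde f\le1$ and $|v\partial_x\tilde f|\le\tilde\nu$. Also $\mathcal T(0,\cdot)=J$.

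Let $f\in\overline U$. If $\epsilon$ is small in terms of $R$, then $\sM f$ has $\rho\ge j_0$ and $\Pi\le2\Pi_0$. Lemma \ref{block} then gives $\tilde\nu\ge c>0$ for $p^0\ge R_1$, where $R_1$ depends only on $J$ and $R$. Thus
\[
\tilde f^\sharp\le1_{\{p^0\le R_1\}}+CJ_{\lambda_*}+C\,\sM Q^+(\sM f^\sharp).
\]
For $G\ge0$ we have $\|\sM G\|_N\le2\|G\|_N+C_N\|G\|_0$. Combining this with \eqref{gain} and H\"older's inequality, we obtain
\[
\|\tilde f^\sharp\|_N\le\frac{CR}N\,a_N+C_{N,R}\big(1+a_N^{1-1/N}\big),
\]
where $C$ is independent of $N$. We choose $N_0\ge2CR$, and then each $a_N$ large. With these choices, which are independent of $\epsilon$, we have $J\in U$ and $\mathcal T$ maps into $\mathcal K$.

For fixed $\epsilon$, the functions $\tilde f$ are uniformly Lipschitz in $(x,p)$ on the sets $\{|v|\ge\kappa,\ |p|\le1/\kappa\}$. By the bounds defining $\mathcal K$, their $\mathcal X$ norm outside these sets tends to zero with $\kappa$, uniformly. So $\mathcal T$ has precompact range. It is continuous by Lemma \ref{cont}. We obtain a fixed point $(\tau_\epsilon,f_\epsilon)$ with $f_\epsilon\in\partial U$ or $\tau_\epsilon=\tau_*$.

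\emph{Step 2: removal of the regularization.} The $f_\epsilon$ are equicontinuous in $x$ with values in $L^1$. Along a sequence $\epsilon\to0$, we have $\tau_\epsilon\to\tau$ and $f_\epsilon(x)\rightharpoonup f(x)$ for every $x$. Then also $\sM f_\epsilon(x)\rightharpoonup f(x)$. Let $\tilde A_\epsilon,\tilde\nu_\epsilon$ be the coefficients in \eqref{map}. By Proposition \ref{osc}, $f$ satisfies \eqref{bc} and
\begin{equation}\label{lim}
v\partial_xf+\nu_0f=A_0,\qquad A_0=tA[f]+(1-t)J,\qquad \nu_0=t\nu[f]+1-t,
\end{equation}
and $\tilde\nu_\epsilon\to\nu_0$ in $L^1_{\rm loc}$. The difference $d=f_\epsilon-f$ satisfies
\[
v\partial_xd+\nu_0d=(\tilde A_\epsilon-A_0)-(\tilde\nu_\epsilon-\nu_0)f_\epsilon,
\]
and its incoming values tend to zero. Since $\sM$ is self-adjoint, for each $x$ we have
\[
\int d\;\sM A[\sM f_\epsilon]\,dp=\int(\sM f_\epsilon-f)\,A[\sM f_\epsilon]\,dp+o(1)\le o(1),
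\]
by Proposition \ref{osc}(iii). These integrals are bounded uniformly in $x$. We multiply the equation for $d$ by $d$, integrate over the slab, and drop the nonnegative outgoing terms. This gives $\iint\nu_0d^2\,dp\,dx\to0$.

Moreover $|v\partial_xd|\le\tilde\nu_\epsilon+\nu_0$. Integrating from the incoming boundary, we find
\[
|v|\,(d^\sharp)^2\le|J_{\lambda_\epsilon}-J_\lambda|^2+2\int_{-L}^L|d|\,(\tilde\nu_\epsilon+\nu_0)\,dx\longrightarrow0\quad\text{in }L^1_{\rm loc}(dp).
\]
Hence $f_\epsilon\to f$ in $\mathcal X$. Thus $f\in\overline U$, and $f\in\partial U$ or $\tau=\tau_*$.

\emph{Step 3: the normalization.} Suppose that $\lambda=0$. Then \eqref{bc} gives $\cE(f(-L))\le0\le\cE(f(L))$. By Proposition \ref{Hthm} and \eqref{QD}, $v\partial_xf=0$. So $f=J\in U$, which is excluded.

Therefore $\lambda>0$ and $t=1$, and Proposition \ref{apriori} applies. It gives $\lambda<\lambda_*$, so $f\in\partial U$. It also shows that the first three inequalities defining $U$ are strict. Hence $\cE(f(0))=-\delta$.
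\end{proof}

\section{Proof of the main theorem \ref{main}}

The two conditions are necessary. Indeed, the fluxes are constant, and Proposition \ref{Hthm} gives $S_+\ge S_-$. By Theorem \ref{fluid}, $J_-$ is then supersonic. We now prove that they are sufficient.

\subsection{Choice of the normalization}
Let $\mathcal F$ be the family of admissible functions with $\|f\|_N\le C_N$ for all $N$, where $C_N$ is as in \eqref{ap2}. It does not depend on $\delta$ or $L$.

\begin{lemma}\label{up}
There is $\delta\in(0,\delta_0]$ such that $J$ is the only $G\in\mathcal F$ with
\[
Q(G)=0,\qquad |\Phi(G)-\Phi_-|\le C_*\sqrt\delta,\qquad -\delta\le\cE(G)\le0 .
\]
\end{lemma}

\begin{proof}
Otherwise there are such functions $G_i\ne J$ with $\delta_i\to0$. By Proposition \ref{static}, a subsequence converges strongly and almost everywhere to some $G$ with $Q(G)=0$, $\Phi(G)=\Phi_-$ and $\cE(G)=0$. By \eqref{E}, $H(G)=H(J)<0$. Lemma \ref{equil} shows that $G$, and $G_i$ for large $i$, are Fermi--Dirac states. Theorem \ref{fluid} and \eqref{jump} give $G=J$. The affine functions $\cL(G_i)$ converge almost everywhere, so the main fields converge. Lemma \ref{pos} now gives $\cE(G_i)>0$, a contradiction.
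\end{proof}

\subsection{Existence of the profile}
Fix this $\delta$, and let $f_L$ be given by Proposition \ref{slab}. Then
\[
-\delta\le\cE(f_L(x))\le0\quad(x\le0),\qquad \cE(f_L(x))\le-\delta\quad(x\ge0).
\]
Along a sequence $L\to\infty$, we have $f_L(x)\rightharpoonup f(x)\in\mathcal F$ for every $x\in\R$, and $\Phi(f_L)\to\Phi(f)$. By Proposition \ref{osc}, $f$ solves \eqref{UU} on $\R$.

Fatou's lemma and \eqref{ap2} give $\int_\R\liminf_LD(f_L(x))\,dx\le C_*$. We can therefore choose $x_i^\pm\to\pm\infty$ and $L_i^\pm\to\infty$ such that
\[
D\big(f_{L_i^\pm}(x_i^\pm)\big)\to0,\qquad f_{L_i^\pm}(x_i^\pm)-f(x_i^\pm)\rightharpoonup0 .
\]
By Proposition \ref{static}, subsequences of $f_{L_i^\pm}(x_i^\pm)$ converge strongly to functions $G_\pm\in\mathcal F$ with $Q(G_\pm)=0$ and $\Phi(G_\pm)=\Phi(f)$.

Lemma \ref{up} gives $G_-=J_-$, and therefore $\Phi(f)=\Phi_-$. Next, $\cE(G_+)\le-\delta$, so $H(G_+)<H(J_-)<0$. By Lemma \ref{equil} and Theorem \ref{fluid}, $G_+=J_+$. We have shown that
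\begin{equation}\label{special}
f(x_i^\pm)\rightharpoonup J_\pm .
\end{equation}

By Proposition \ref{Hthm}, the bounded function $\cE(f(x))$ has limits $\cE_\pm$ at $\pm\infty$, and $\int_\R D(f)\,dx<\infty$. Given any $x_i\to\pm\infty$, there are points $\tilde x_i$ with $\tilde x_i-x_i\to0$ and $D(f(\tilde x_i))\to0$. By Proposition \ref{static} and uniform continuity, a subsequence of $f(x_i)$ converges strongly to some $G$ with
\[
Q(G)=0,\qquad \Phi(G)=\Phi_-,\qquad \cE(G)=\cE_\pm .
\]
Applied to the sequences in \eqref{special}, this shows that $\cE_\pm=\cE(J_\pm)$. For an arbitrary sequence we then have $H(G)=H(J_\pm)<0$. So $G$ is a Fermi--Dirac state, and $G=J_\pm$ by Theorem \ref{fluid}. Thus $f(x)\to J_\pm$ in every norm $\|\cdot\|_N$.

\subsection{Continuity of the profile}
By Lemma \ref{cont}, the coefficients $A,B,\nu$ of $f$ are continuous on $\R\times\R^3$. As $x\to\pm\infty$ they converge, locally uniformly in $p$, to the positive coefficients of $J_\pm$. Hence, for almost every $p$ and all $x$,
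\begin{equation}\label{duh}
f(x,p)=\int_0^\infty A(x-vt,p)\exp\Big(-\int_0^t\nu(x-v\tau,p)\,d\tau\Big)dt .
\end{equation}
The same formula holds for $1-f$, with $B$ in place of $A$. So $0<f(x,\cdot)<1$ almost everywhere for every $x$, and consequently $A,B>0$ everywhere.

It follows that $\nu$ has a positive lower bound on $\R\times\{|p|\le R\}$ for each $R$. Formula \eqref{duh} then defines a continuous representative of $f$ on all of $\R\times\R^3$, including $v=0$. It takes values in $(0,1)$ and converges to $J_\pm$ locally uniformly. The proof of Theorem \ref{main} is complete.

\section{Conclusions}

The ideal relativistic Fermi gas is genuinely nonlinear at all densities and positive temperatures, and each of its admissible shocks has a continuous kinetic structure. In contrast with hyperbolic moment theories, no sub-shock appears at any strength.

We have not proved uniqueness, a rate of convergence in $x$, or stability of the profile. The sign in Proposition \ref{osc}(iii) uses the isotropy of the scattering. Bosons are not covered, because for them this sign is reversed and the weight $w$ is not log-concave.

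\setcounter{equation}{0}\setcounter{lemma}{0}
\renewcommand{\theequation}{A.\arabic{equation}}
\renewcommand{\thelemma}{A.\arabic{lemma}}

\section*{Appendix 1: Collision integrals and their properties}

We recall the elementary inequalities (see \cite{GS})
\begin{equation}\label{kin}
s\le4p^0q^0,\qquad g\ge\frac{|p-q|}{\sqrt{p^0q^0}},\qquad 1-\hat p\cdot\hat q-\frac1{p^0q^0}\le v_\phi\le\min\Big(2,\frac g{\sqrt{p^0q^0}}\Big),
\end{equation}
where $\hat p\cdot\hat q$ is the Euclidean product. With $d\sigma=dp/p^0$, a computation in the center-of-momentum frame gives
\begin{equation}\label{delta}
\iint\delta^4(p+q-p'-q')\,\Psi\,d\sigma(p')\,d\sigma(q')=\frac{2\pi g}{\sqrt s}\av\Psi=\frac{4\pi p^0q^0}s\,v_\phi\av\Psi .
\end{equation}

\begin{lemma}\label{sphere}
For fixed $p\ne q$, the momenta $p'$ and $q'$ have the same distribution. Moreover:
\begin{enumerate}
\item[(i)] $p'^1$ is uniformly distributed on an interval of length at least $g$ which contains $p^1$. In particular $\av{|p'^1|^{-3/4}}\le C\max(g,|p^1|)^{-3/4}$.
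\item[(ii)] $\av{(p'^0)^N}\le(p^0+q^0)^N/(N+1)$ for $N\ge1$.
\item[(iii)] For $0<\kappa<1$, the probability that $g(p,p')<\kappa g$ is $\kappa^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $p',q'=\frac12(p+q)\pm\frac g2\Omega$, where $\Omega$ is uniformly distributed on the unit sphere of the spacelike subspace orthogonal to $p+q$. One value of $\Omega$ gives $p'=p$. Linear functions on a two-dimensional sphere are uniformly distributed, and $\Omega^1$ has maximum $\sqrt{1+(p^1+q^1)^2/s}\ge1$. This proves (i). Likewise, $p'^0$ is uniform on a concentric subinterval of $[0,p^0+q^0]$, so (ii) follows by convexity. Finally $g(p,p')=g\sin(\vartheta/2)$, where $\vartheta$ is the scattering angle, and this gives (iii).
\end{proof}

By (ii) and $v_\phi\le2$, every $G\ge0$ satisfies, for integers $N\ge2$,
\begin{equation}\label{gain}
\|Q^+(G)\|_N\le\frac4{N+1}\|G\|_0\|G\|_N+C_N\|G\|_1\|G\|_{N-1}.
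\end{equation}

\begin{lemma}\label{carleman}
For every $p$, and all nonnegative functions $\Psi$ and $E$ of $p'$,
\[
\int\frac{v_\phi}s\av{\Psi(p')\,1_{\{q^0\le E(p')\}}}dq\le\frac1{2p^0}\int\frac{E(p')\,\Psi(p')}{p'^0\,g(p,p')}\,dp' .
\]
\end{lemma}

\begin{proof}
Integrating out $q'$ in \eqref{delta} leaves $\delta\big((p'-p)\cdot(p'-q)\big)\,d\sigma(p')$. The vector $a=(p'-p)/g(p,p')$ is a spacelike unit vector. It therefore suffices to show that
\[
\int_{q^0\le E}\delta(a\cdot q-\beta)\,d\sigma(q)\le2\pi E\qquad(\beta\in\R).
\]
Choose coordinates $\tilde q$ in which $a$ is the first spatial axis and the original time axis is $(\cosh\alpha,\sinh\alpha,0,0)$. The measure becomes $d\tilde q^0\,d\phi$, where $\phi$ is the azimuth and $\tilde q^0\ge|\beta|$. Also
\[
q^0\ge\tilde q^0\cosh\alpha-|\beta\sinh\alpha|\ge\tilde q^0-|\beta| .
\]
So $\tilde q^0$ ranges over an interval of length at most $E$.
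\end{proof}

\begin{lemma}\label{cont}
On a uniformly admissible family, $A[f]$ and $B[f]$ are continuous functions of $p$, uniformly bounded on bounded sets. They satisfy $B[f]\le2\rho$ and $\|A[f]\|_N\le C_N\rho\|f\|_N$. If $f_i\to f$ in $L^1$ within the family, then $A[f_i]\to A[f]$ and $B[f_i]\to B[f]$ locally uniformly.
\end{lemma}

\begin{proof}
The two inequalities follow from $v_\phi\le2$ and Lemma \ref{sphere}(ii). Let $p$ range over a bounded set. By \eqref{kin}, $1/g(p,\cdot)$ is then bounded in $L^2_{\rm loc}$.

The part $q^0>R$ of $B$ is at most $2\|f\|_1/R$. In the same part of $A$ we may assume by symmetry that $p'^0\ge q'^0$, so that $R<q^0\le2p'^0$. Lemma \ref{carleman} bounds this part by
\[
C\int_{p'^0>R/2}\frac{p'^0f(p')}{g(p,p')}\,dp',
\]
which tends to zero uniformly as $R\to\infty$.

The part $q^0\le R$ is a trilinear form in three bounded functions, of $q$, $p'$ and $q'$, on a fixed ball. By Lemma \ref{carleman}, it is bounded by the $L^2$ norm of any one of them times the sup norms of the other two. It is continuous in $p$ when the three functions are continuous. The statements follow by approximation.
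\end{proof}

\section*{Appendix 2: Estimates of the Pauli blocking and of the moments}

In this appendix $f$ is admissible, with $\rho\ge j_0$ and $\Pi\le2\Pi_0$. Constants depend only on $j_0$ and $\Pi_0$, and on the parameters indicated. Let $E_*\le2\|f\|_1/\rho$ be a median energy, so that $\int_{p^0\le E_*}f\,dp=\rho/2$. Put
\[
\nu_<(p)=\int_{q^0\le p^0}v_\phi f_*\,dq,\qquad B_<(p)=\int_{q^0\le p^0}v_\phi f_*\av{(1-f')(1-f'_*)}dq\le\nu[f](p).
\]

\begin{lemma}\label{block}
There are positive constants $c,C,R_0$ such that
\[
B_<\ge\tfrac12\nu_<-C\rho\,(p^0)^{-1/3}\ \text{ for all }p,\qquad \nu_<\ge c\rho\ \text{ for }p^0\ge\max(R_0,E_*).
\]
\end{lemma}

\begin{proof}
For the first inequality we may assume that $\gamma:=(p^0)^{1/3}\ge2$. Partners with $g<\gamma$ have $v_\phi\le\gamma^2/p^0=1/\gamma$, so they contribute at most $\rho/\gamma$ to $\nu_<$.

For $g\ge\gamma$, call $p'$ \emph{good} if $|p'^1|\ge g/10$ and $g(p,p')\ge g/10$. By Lemma \ref{sphere}, $p'$ fails to be good with probability at most $0.21$. Hence
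\[
\av{(1-f')(1-f'_*)}\ge1-2\av{f'}\ge\tfrac12-2\av{f'1_{\rm good}} .
\]
For good $p'$ we have $s\le2g^2\le200\,(p'^1)^2$ and $g(p,p')\ge\gamma/10$. We use $f_*\le1$ and apply Lemma \ref{carleman} with $E=p^0$:
\[
\int_{q^0\le p^0,\ g\ge\gamma}v_\phi f_*\av{f'1_{\rm good}}dq\le\frac{1000}\gamma\int\frac{(p'^1)^2}{p'^0}f(p')\,dp'=\frac{1000\,\Pi}\gamma .
\]
Since $\Pi\le C\rho$, the first inequality follows.

For the second, \eqref{kin} and axial symmetry give
\[
\nu_<\ge\int_{q^0\le p^0}(1-|v_*|)f_*\,dq-\frac\rho{p^0},\qquad v_*=\frac{q^1}{q^0}.
\]
If $|v_*|>1-\kappa\ge\frac12$, then $v_*^2q^0\ge\frac14(2\kappa)^{-1/2}$. The mass of such particles is at most $4\Pi\sqrt{2\kappa}$, which is at most $\rho/4$ for a small fixed $\kappa$. Thus $\nu_<\ge\kappa\rho/4-\rho/p^0$ when $p^0\ge E_*$.
\end{proof}

Particles with $v$ close to zero are not controlled by $\Pi$. We therefore use a weight which is peaked at $v=0$.

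\begin{lemma}\label{povzner}
For every sufficiently large $r$ there is $\theta\in(0,1]$ such that the weight $\varphi=(p^0)^r(|v|+\theta)^{-1/2}$ satisfies
\[
\int\varphi\,Q(f)\,dp\le-c\rho\|f\|_r+C_r .
\]
\end{lemma}

\begin{proof}
By \eqref{weak} and the symmetry between $p$ and $q$,
\begin{equation}\label{pov1}
\int\varphi\,Q(f)\,dp\le\iint_{q^0\le p^0}2v_\phi\av{\varphi'}ff_*\,dq\,dp-\int B_<\,\varphi f\,dp .
\end{equation}
Let $q^0\le p^0$ and $\xi=\max(|v|,g/p^0)$. Since $|p'^1|/p'^0\ge|p'^1|/(2p^0)$, H\"older's inequality with exponents $3$ and $3/2$ and Lemma \ref{sphere} give
\[
2\av{\varphi'}\le C_0\,r^{-1/3}\Big(1+\frac{q^0}{p^0}\Big)^r\Big(\frac{|v|+\theta}{\xi+\theta}\Big)^{1/2}\varphi(p),
\]
with an absolute constant $C_0$. Take $r$ so large that $C_0r^{-1/3}\le1/12$. Then $2\av{\varphi'}\le\varphi(p)/4$, unless
\[
q^0>p^0/r\qquad\text{and}\qquad g/p^0\le4^r(|v|+\theta).
\]
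For these exceptional pairs, \eqref{kin} gives $v_\phi\le C_r(|v|+\theta)$. Hence
\[
2v_\phi\av{\varphi'}\le C_r(|v|+\theta)^{1/2}(p^0)^r\le C_r\theta^{1/2}(p^0)^r+C_{r,\theta}\,v^2p^0\,(q^0)^{r-1}.
\]
We insert these bounds in \eqref{pov1} and use Lemma \ref{block} and $\Pi\le C\rho$:
\[
\int\varphi\,Q(f)\,dp\le-\frac14\int\nu_<\,\varphi f\,dp+C_r\theta^{1/2}\rho\|f\|_r+C_{r,\theta}\,\rho\|f\|_{r-1/3}.
\]
The region $p^0\ge E_*$ carries at least half of $\|f\|_r$. Also $\varphi\ge(p^0)^r/2$ and $f\le1$. Lemma \ref{block} therefore gives
\[
\int\nu_<\,\varphi f\,dp\ge c\rho\,(\|f\|_r-C_r),
\]
with constants independent of $\theta$. We fix $\theta$ so small that the second term is absorbed. Since $f\le1$, we have $\|f\|_{r-1/3}\le\epsilon\|f\|_r+C_{r,\epsilon}$ for every $\epsilon>0$. This gives the upper bound $-c\rho\|f\|_r+C_r\rho$. The statement follows, with new constants, because $\rho\le\|f\|_r$.
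\end{proof}

\section*{Appendix 3: Proof of Proposition \ref{gnl} for the genuine nonlinearity}

We use the notation of Section 3. Since $\ell$ is the projection of $\chi$, the modulus $K$ is the maximum of $\int(2\cN l-\cN'l^2)\,w\,dE$ over affine functions $l$, and it is attained at $l=\ell$. We also have $\partial F=w\ell$, so $\partial w=-(w\ell)'$. We differentiate the maximum and integrate by parts. Using $\int\cN\ell w\,dE=\int\cN'\ell^2w\,dE=K$, we obtain
\begin{equation}\label{dK}
\partial K=\int w\ell\,\big(2\cN\ell-\cN'\ell^2\big)'dE=2K-\int\frac{\cN''}{\cN'}\,\ell^3\,dm .
\end{equation}
Put $k=E-1$ and $\ell=\ell_0+bk$, and denote by a bar the mean with respect to the normalized measure $m$. Then
\[
\frac{\cN''}{\cN'}=\frac1{2k}+\frac1{2(k+2)}+\frac1{k+1}.
\]

We first locate $\ell_0$. The function $\chi-\ell$ is strictly concave and orthogonal to the affine functions. It therefore changes sign twice and is negative at $k=0$, so $\ell_0>0$. Next, $\ell_0+b\bar k=\bar\chi$, while $\chi<(1+k)/3$ and $\chi\le2k/3$. With \eqref{b}, this gives
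\begin{equation}\label{l0}
0<\ell_0<b,\qquad \ell_0\le\big(\tfrac23-b\big)\bar k .
\end{equation}

The density of $m$ has the form $k^{1/2}e^{-\Theta(k)}$ with $\Theta$ convex, because $w=F(1-F)/T$ and $(k+1)\sqrt{k+2}$ are log-concave. Integration by parts gives $\overline{\Theta'}=\frac12\overline{k^{-1}}$ and $\overline{k\Theta'}=\frac32$. Since $\Theta'$ is increasing, $\overline{k\Theta'}\ge\bar k\,\overline{\Theta'}$. Hence
\[
\bar k\;\overline{k^{-1}}\le3 .
\]
It follows that
\[
\overline{\ell^2/k}=\ell_0^2\,\overline{k^{-1}}+2\ell_0b+b^2\bar k\le\frac{3(\ell_0+b\bar k)^2}{\bar k}\le\frac{3\,\overline{\ell^2}}{\bar k}.
\]
By \eqref{l0}, $0<\ell<b(k+1)$, and so $\ell\,\cN''/\cN'\le2b+\ell_0/(2k)$. We conclude that
\[
\int\frac{\cN''}{\cN'}\,\ell^3dm\le\Big(2b+\frac{3\ell_0}{2\bar k}\Big)K\le\Big(1+\frac b2\Big)K<\frac43K .
\]
By \eqref{dK}, $\partial K>\frac23K$. Since $c_s^2<1/3$, \eqref{G} gives $\mathcal G>1/3$. \qed

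\medskip
The same argument applies to $F=e^{(\mu-E)/T}$. It thus gives another proof of the genuine nonlinearity of the monatomic Synge gas, established in \cite{RXZ}.

\end{document}
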